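\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{An arithmetic cause of divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for a linear differential equation over $\Q(x)$, a Galois-stable block of formal solutions at an irregular singularity converges only when it is algebraic.
This solves the convergence problem for power series solutions of second order equations over $\Q(x)$, and makes the triviality of Stokes matrices decidable in every order.
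We also show that no quadratic field contains both a Mathieu or spheroidal eigenvalue and its non-zero parameter.
\end{abstract}

\maketitle

Euler's series $\sum_{n\ge0}(-1)^nn!\,x^n$ satisfies the equation
\[
x^2y''+(3x+1)y'+y=0
\]
and converges for no $x\ne0$.
Divergence is the rule for formal solutions at an irregular singular point, but the rule has exceptions.
If $C(x)=(1-\sqrt{1-4x})/(2x)$, then the convergent series $\exp(C(x)-1)$ also satisfies a second order equation over $\Q(x)$ that is irregular at the origin, a second solution being $\exp(1/x-C(x))$.
The problem of recognising the exceptions goes back to Poincar\'e \cite{Po86}, Hamburger \cite{Ha88} and Perron \cite{Pe11}; see \cite[Chapter~XVII]{In26} for the classical theory.
In modern terms, one has to decide whether certain Stokes multipliers vanish.
These numbers can be computed to any precision \cite{Ho07a,Ho07b,LMR26}, which can certify that they are non-zero but not that they are zero.
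They are known in closed form only for special equations, mostly hypergeometric ones, and in a family with an accessory parameter they do vanish from time to time for no algebraic reason.
To our knowledge, no finite test for convergence has been available even in order two.
In this note we show that such accidents do not happen over the rationals, and we obtain a test.

\section{A second order example of divergence}
\label{s1}

For real $s$, let $\C[[x]]_s$ be the ring of series $\sum f_nx^n$ such that $|f_n|\le M^{n+1}n!^s$ for some~$M$.
Thus $s=0$ gives the convergent series and $s=-1$ the entire functions of exponential type.
These rings are stable under differentiation and under removing a factor~$x$.
For $s\ge0$, their elements with non-zero constant term are invertible.
Throughout, $K$ is a number field, $\cO_K$ is its ring of integers, and $\sigma$ runs over the $[K:\Q]$ embeddings of $K$ into~$\C$.

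\begin{theorem}
\label{th-two}
Let $f\in K[[x]]$ be a non-zero solution of an equation
\[
y''+a_1y'+a_0y=0,\qquad a_0,a_1\in K(x),
\]
with an irregular singularity at $x=0$.
If $\sigma f\in\C[[x]]_{s_\sigma}$ for all $\sigma$, and $\sum_\sigma s_\sigma\le0$, then $f'/f$ is algebraic of degree at most $2$ over $K(x)$.
In particular, for $K=\Q$ the series $f$ converges if and only if $f'/f$ is algebraic.
\end{theorem}

The example above shows that degree $2$ occurs.
Solutions with an algebraic logarithmic derivative are those sought by Kovacic's algorithm \cite{Ko86}.
We prove Theorem~\ref{th-two} in Section~\ref{s2}, and first use it to see what the accidental zeros of Stokes multipliers cannot be.

Consider the confluent Heun equation
\begin{equation}
z(1-z)\phi''+\big(\gamma-(\gamma+\delta)z\big)\phi'+(\lambda-\kappa z)\phi=0 .
\label{heun}
\end{equation}
Two classical eigenvalue problems \cite{MS54} ask for its entire solutions.
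The eigenfunctions of Mathieu's equation $y''+(a-2q\cos2v)y=0$ of period $2\pi$ have the form $\cos^iv\,\sin^jv\,\phi(\cos^2v)$ with $i,j\in\{0,1\}$ and $\phi$ entire; here
\[
\gamma=i+\tfrac12,\quad \delta=j+\tfrac12,\quad \kappa=q,\quad 4\lambda=a+2q-(i+j)^2 .
\]
The eigenfunctions of the spheroidal equation
\[
\big((1-x^2)y'\big)'+\Big(\chi-c^2x^2-\frac{m^2}{1-x^2}\Big)y=0,\qquad m=0,1,2,\dots,
\]
have the form $x^i(1-x^2)^{m/2}\phi(x^2)$ with $i\in\{0,1\}$ and $\phi$ entire; here
\[
\gamma=i+\tfrac12,\quad \delta=m+1,\quad 4\kappa=c^2,\quad 4\lambda=\chi-(m+i)(m+i+1).
\]

\begin{theorem}
\label{th-eig}
Let $\gamma,\delta$ be positive rationals and let $\kappa\ne0$.
If \eqref{heun} has a non-zero entire solution, then $[\Q(\kappa,\lambda):\Q]>2$.
In particular, $[\Q(q,a):\Q]>2$ for every Mathieu eigenvalue $a$ with $q\ne0$, and $[\Q(c^2,\chi):\Q]>2$ for every spheroidal eigenvalue $\chi$ with $c\ne0$.
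\end{theorem}

\begin{proof}
Suppose that $K=\Q(\kappa,\lambda)$ has degree at most $2$.
The Taylor coefficients of the entire solution satisfy
\begin{equation}
(n+1)(n+\gamma)\phi_{n+1}=\big(n(n-1+\gamma+\delta)-\lambda\big)\phi_n+\kappa\phi_{n-1},\qquad \phi_{-1}=0,
\label{phi-rec}
\end{equation}
so we may take $\phi_0=1$ and $\phi_n\in K$.
For large $n$ the recursion gives $|\phi_n|\le2|\phi_{n+1}|+2|\kappa|n^{-2}|\phi_{n-1}|$.
The finite quantities $M_n=\sup_{j\ge n}4^j|\phi_j|$ therefore obey $M_n\le\frac12M_n+8|\kappa|n^{-2}M_{n-1}$, whence $\phi\in\C[[z]]_{-2}$.

Put $f_n=\gamma(\gamma+1)\cdots(\gamma+n-1)\,\phi_n$ and $f=\sum f_nx^n$, so that $f\in\C[[x]]_{-1}$.
By \eqref{phi-rec}, all conjugates of $\phi_n$ grow at most geometrically, so $\sigma f\in\C[[x]]_1$ for every~$\sigma$.
The same recursion shows that
\begin{equation}
x^2f''+\big(\kappa x^2+(\gamma+\delta)x-1\big)f'+(\kappa\gamma x-\lambda)f=0 .
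\label{dche}
\end{equation}
Theorem~\ref{th-two} applies, with $s_\sigma=-1$ for the given embedding and $s_\sigma=1$ for the other one, if there is one.
Thus the meromorphic function $f'/f$ is algebraic, hence rational, and $f$ is $e^{\mu x}$ times a polynomial, of degree $l$ say.
The two highest powers of $x$ in \eqref{dche} now give either $\mu=0$ and $\kappa(l+\gamma)=0$, or $\mu=-\kappa$ and $\kappa(l+\delta)=0$.
Both cases are impossible.
\end{proof}

\begin{remark}
For Mathieu's equation, rational pairs $(q,a)$ are excluded by an elementary argument: the Fourier coefficients would have geometrically bounded denominators, while they decay factorially.
In a real quadratic field this decay is exactly offset by the growth of the conjugates.
That is the borderline case $\sum_\sigma s_\sigma=0$ of Theorem~\ref{th-two}.
\end{remark}

\begin{remark}
Let $\mathscr C$ be the H\"ormander--Bernhardsson constant and $L=L_\tau(1)$ its companion from \cite{BORS25}.
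After rescaling, \cite[Theorem~1.1]{BORS25} provides a solution of
\[
x^2f''+(2x-1)f'+\Big(\frac{\pi^2}{16\mathscr C^2}\,x^2+\frac{L}{2\mathscr C}\Big)f=0
\]
that is entire of exponential type and has infinitely many zeros.
As above, it follows that $[\Q(\pi^2/\mathscr C^2,L/\mathscr C):\Q]>2$.
Degree $1$ is also excluded by the integrality of the coefficients of $f(x)f(-x)$, proved in \cite{FRZ26,ND26}.
\end{remark}

\section{A general divergence statement}
\label{s2}

Consider a system
\begin{equation}
\theta y=Ay,\qquad \theta=t\,\frac{d}{dt},\quad A\in M_n(K(t)).
\label{sys}
\end{equation}
We use the theorem of Hukuhara, Turrittin and Levelt \cite[Chapter~3]{PS03}.
After replacing the variable by one of its roots and $K$ by a finite extension, which we assume done, the system has a formal fundamental matrix
\[
H(t)\,t^Le^{Q},\qquad H\in GL_n\big(K((t))\big),\quad Q=\diag(q_1,\dots,q_n),
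\]
where $q_i\in t^{-1}K[t^{-1}]$ and $L\in M_n(K)$ commutes with~$Q$.
For a subset $S$ of $\{q_1,\dots,q_n\}$, the \emph{block} $V_S\subseteq K((t))^n$ is the span of those columns of $H$ for which $q_i\in S$.
It does not depend on the choice of~$H$.
We call a block \emph{algebraic} if it has a basis whose entries are algebraic over $K(t)$.
We say that $\sigma V_S$ has \emph{type} $s$ if its $\C((t))$-span has a basis with entries in $\C[[t]]_s$, and that it \emph{converges} if it has type~$0$.

\begin{theorem}
\label{th-main}
Let $V$ be a block such that $\sigma V$ has type $s_\sigma$ for every $\sigma$.
If $\sum_\sigma s_\sigma\le0$, then $V$ is algebraic.
In particular, a block that converges under all embeddings of $K$ is algebraic.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th-two}]
Write the equation as a system for $(y,xy')$.
Extending $K$ or extracting a root of $x$ only multiplies $\sum_\sigma s_\sigma$ by a positive factor.
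One of $q_1,q_2$ is zero because $f$ is a solution, and the other is not because the singularity is irregular.
So $(f,xf')$ spans the block $V_{\{0\}}$, and $f'/f$ is algebraic by Theorem~\ref{th-main}.
Each conjugate of $f'/f$ is a Puiseux series that defines a line stable under the system.
Since $q_1\ne q_2$, there are only two such lines.
Conversely, if $f'/f$ is algebraic, then the power series $xf'/f$ converges, and so does~$f$.
\end{proof}

To prove Theorem~\ref{th-main} we first put the system in a convenient form.
The hypothesis and the conclusion are unaffected by gauge transformations in $GL_n(K(t))$ and by rescaling~$t$.
Applying the gauge transformation given by a long enough truncation of $H$, we arrange that $H\equiv1$ modulo a high power of~$t$.
Then
\[
A=\Lambda+B,\qquad \Lambda=\theta Q=\diag(\lambda_1,\dots,\lambda_n),
\]
where the rational matrix $B$ has no pole at $t=0$.
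We may assume that $V$ is spanned by the first $r$ columns of $H$, with $0<r<n$.
Call a pair $(i,j)$ \emph{mixed} if exactly one of $i,j$ exceeds~$r$.
For such a pair, $\lambda_i-\lambda_j$ has a pole at $t=0$.

Let $E=\diag(1,\dots,1,0,\dots,0)$ have rank $r$.
The projector $\Pi=HEH^{-1}$ has image $V$ and satisfies
\[
\Pi\equiv E\bmod t,\qquad \theta\Pi=[A,\Pi],\qquad \Pi^2=\Pi .
\]
The differential equation alone would make us divide by $m$ to find some of the coefficients of $t^m$.
As in \cite[proof of Theorem~3]{FRZ26}, a quadratic relation removes this division; for the integrality of formal splittings see also \cite[Lemma~A.1]{Se25}.
Namely,
\begin{equation}
\begin{aligned}
\Pi_{ij}&=(\lambda_i-\lambda_j)^{-1}\big(\theta\Pi-[B,\Pi]\big)_{ij} &&\text{if $(i,j)$ is mixed},\\
(\Pi-E)_{ij}&=\pm\big((\Pi-E)^2\big)_{ij} &&\text{otherwise}.
\end{aligned}
\label{fix}
\end{equation}
For mixed pairs, $(\lambda_i-\lambda_j)^{-1}$ and the entries of $(\lambda_i-\lambda_j)^{-1}B$ are rational functions vanishing at $t=0$.
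After multiplying $t$ by a suitable integer, they lie in $t\,\cO_K[[t]]$.
Then \eqref{fix} shows, by induction on the power of $t$, that
\[
\Pi\in M_n\big(\cO_K[[t]]\big).
\]

Integrality is not enough, because we have no control over the radius of convergence.
The missing ingredient is that vanishing to a high order forces divisibility by many primes.

\begin{theorem}
\label{th-div}
There are $\varepsilon>0$ and $p_0$ with the following property.
Let $F\in\cO_K[[t]]$ be a polynomial over $\cO_K$ in $t$ and the entries of $\Pi$, of degree at most $N$ in $t$ and of total degree at most $D$ in the entries.
If $F\equiv0\bmod t^m$ and $\fp$ lies above a prime $p\ge p_0$, then $\fp$ is unramified and every coefficient of $F$ has $\fp$-adic valuation at least
\[
\frac{\varepsilon m-N}{p}-D-1 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Split the first $r$ columns of $\Pi$ into the upper $r\times r$ part $\Pi'\equiv1\bmod t$ and the lower part $\Pi''$.
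Then $V$ is spanned by the columns of $\binom{1}{Y}$, where $Y=\Pi''(\Pi')^{-1}$.
Suppose that some entry $y\in\cO_K[[t]]$ of $Y$ is transcendental over $K(t)$.
Each $\sigma y$ is a quotient of two minors of any basis of $\sigma V$, so
\[
\sigma y=u_\sigma/w_\sigma,\qquad u_\sigma,w_\sigma\in\C[[t]]_{s_\sigma},\quad w_\sigma(0)=1 .
\]
In particular, all $\sigma y$ lie in $\C[[t]]_s$, where $s=\max(0,\max_\sigma s_\sigma)$.

Fix an integer $\ell\ge2$ and put $D=\ell^2$.
Let $T$ be a large integer and $N=\lfloor T/\ell\rfloor$; the implied constants below may depend on $\ell$ but not on~$T$.
We look for a non-zero $\Phi\in\cO_K[t,Z]$, of degrees at most $N$ in $t$ and $D$ in $Z$, with $\Phi(t,y)\equiv0\bmod t^T$.
This is a system of $T$ linear equations in more than $\ell T$ unknowns.
Its coefficients lie in $\cO_K$ and have conjugates bounded by $T!^se^{O(T)}$.
By Siegel's lemma \cite[Chapter~I]{La66}, there is a solution whose coefficients have conjugates bounded by $T!^{s/(\ell-1)}e^{O(T)}$.
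Since $y$ is transcendental,
\[
\Phi(t,y)=a\,t^m+O(t^{m+1}),\qquad 0\ne a\in\cO_K,\quad m\ge T\ge\ell N .
\]

The series $F=(\det\Pi')^D\Phi(t,y)$ has the same leading term, and it is a polynomial in $t$ and the entries of $\Pi$, of degree at most $rD$ in the latter.
Apply Theorem~\ref{th-div} for all primes $p_0\le p\le m$.
Using $\sum_{p\le m}(\log p)/p=\log m+O(1)$ and $\sum_{p\le m}\log p=O(m)$, we get
\begin{equation}
\sum_\sigma\log|\sigma a|\ge[K:\Q]\Big(\varepsilon-\frac1\ell\Big)m\log m+O(m).
\label{low}
\end{equation}

On the other hand, $\sigma a$ is the coefficient of $t^m$ in $w_\sigma^D\,(\sigma\Phi)(t,u_\sigma/w_\sigma)$.
This series is a linear combination of the $t^iu_\sigma^jw_\sigma^{D-j}$ with $i\le N$ and $j\le D$, and $u_\sigma^jw_\sigma^{D-j}\in\C[[t]]_{s_\sigma}$.
As $0\le\log m!-\log(m-i)!\le(m/\ell)\log m$ for $i\le N$, we obtain
\begin{equation}
\log|\sigma a|\le\Big(s_\sigma+\frac{|s_\sigma|}{\ell}+\frac{s}{\ell-1}\Big)m\log m+O(m).
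\label{up}
\end{equation}
Compare \eqref{low} with \eqref{up}, letting first $T$ and then $\ell$ tend to infinity.
The result is $\sum_\sigma s_\sigma\ge\varepsilon[K:\Q]>0$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-div}]
We show that $\Pi$ is algebraic modulo $\fp$, and then that its reductions modulo $p^j$ are functions of degree $O(pj)$ on one and the same curve.

Write $t^{-1}A=A_1/g$, where $g$ and the entries of $A_1$ are polynomials over $\cO_K$ of degree at most $h$, and $h\ge1$.
Choose $p_0>n!^2$ so large that every $\fp$ above $p\ge p_0$ has the following properties: it is unramified, $\Lambda$ is $\fp$-integral, and the lowest Laurent coefficients of $g$ and of the mixed differences $\lambda_i-\lambda_j$ are $\fp$-units.
Fix such a~$\fp$.
In this proof, $O(p)$ denotes a quantity bounded by $p$ times a constant that depends only on $n$ and~$h$.

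Let $W$ be the completion of $\cO_K$ at $\fp$ and $k$ its residue field.
The $p$-adic completion $\mathcal E$ of $W((t))$ is a complete discrete valuation ring with uniformiser $p$ and residue field $k((t))$.
A bar denotes reduction modulo~$p$.
Put $\partial=d/dt$ and $\nabla X=\partial X-[t^{-1}A,X]$, so that $\nabla\Pi=0$.

\smallskip
\emph{Step 1: the $p$-curvature.}
Let $\mathcal D=\partial-t^{-1}\bar A$ act on $k((t))^n$.
The operator $\mathcal D^p$ is $k((t))$-linear, and $\Psi=\bar g^p\mathcal D^p$ is a matrix of polynomials of degree at most~$hp$.
Since $\nabla X=[\mathcal D,X]$ on $M_n(k((t)))$, we have
\begin{equation}
\nabla\Psi=0,\qquad \bar g^p\,\nabla^pX=[\Psi,X].
\label{pcurv}
\end{equation}
In particular $\Psi$ commutes with $P=\bar\Pi$.
Let $\chi_1$ and $\chi_2$ be the characteristic polynomials of $\Psi$ on the image and on the kernel of $P$, with roots $\xi_1,\dots,\xi_r$ and $\xi_{r+1},\dots,\xi_n$.

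The space $\mathcal X=\{X\in M_n(k((t))):PX+XP=X\}$ is stable under $\nabla$, and $\nabla$ is injective on it.
Indeed, let $X\in\mathcal X$ have order $v$ at $t=0$.
As $P\equiv E\bmod t$, some mixed entry $X_{ij}$ has order exactly~$v$.
Then
\[
(t\nabla X)_{ij}=\theta X_{ij}-[\bar B,X]_{ij}-(\bar\lambda_i-\bar\lambda_j)X_{ij}
\]
has order less than $v$, so it is non-zero.
By \eqref{pcurv}, $\ad\Psi$ is injective on $\mathcal X$ too.
Its characteristic polynomial on $\mathcal X$ is
\[
\omega(Z)=\prod_{i\le r<j}\big(Z^2-(\xi_i-\xi_j)^2\big).
\]
Hence the resultant $\rho=\prod_{i\le r<j}(\xi_i-\xi_j)$ of $\chi_1$ and $\chi_2$ is non-zero, and $\omega(0)=\pm\rho^2$.

Let $\F\subset k((t))$ be the field generated over $k(t)$ by the coefficients of $\chi_1$ and~$\chi_2$.
It lies in a splitting field of $\det(Z-\Psi)$, so it is separable of degree $e\le n!$ over $k(t)$.
Those coefficients are killed by $\partial$.
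This follows from Newton's identities, since $\partial\tr X=\tr\nabla X$ and $\nabla$ kills $\Psi^jP$ and $\Psi^j(1-P)$.

Extend the degree from $k(t)$ to its algebraic closure.
For $z$ integral over $k[t]$, let $\|z\|$ be the largest degree of a conjugate of~$z$.
The $\xi_i$ are integral with $\|\xi_i\|\le hp$, so the coefficients of $\chi_1,\chi_2$ are integral with $\|\cdot\|\le nhp$.
As $|k|>e^2$, some $k$-linear combination $\eta$ of them generates~$\F$.
Its minimal polynomial $\mu=Z^e+\mu_1Z^{e-1}+\dots+\mu_e$ has $\mu_i\in k[t]$ and $\deg\mu_i\le inhp$.
If $z\in\F$ is integral with $\|z\|=O(p)$, then Cramer's rule for the Vandermonde system of the conjugates of $\eta$ gives
\begin{equation}
z\disc\mu=\sum_{i<e}z_i\eta^i,\qquad z_i\in k[t],\quad \deg z_i=O(p).
\label{cramer}
\end{equation}
This applies to the coefficients of $\chi_1,\chi_2$ and to $\Nm(\rho)/\rho$, where $\Nm$ is the norm from $\F$ to $k(t)$.
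Finally, $\partial$ kills $\eta$ and $\rho$, hence also the coefficients of their minimal polynomials, and so it kills $\disc\mu$ and $\Nm(\rho)$.

\smallskip
\emph{Step 2: a filtered ring.}
Lift the $\mu_i$ and $\Nm(\rho)$ to polynomials of the same degrees in $W[t]$.
This gives a monic lift $\tilde\mu$ of $\mu$ and a lift $\nu$ of $\Nm(\rho)$.
By Hensel's lemma, $\tilde\mu$ has a root $\tilde\eta\in\mathcal E$ reducing to~$\eta$.
The polynomial
\[
\delta=g^p\,\nu\disc\tilde\mu\in W[t]
\]
is a unit of $\mathcal E$, has degree $O(p)$, and satisfies $\partial\bar\delta=0$.
For an integer $b$ to be chosen and $j\ge0$, let $R_j\subset\mathcal E$ be the $W$-span of the elements
\[
\delta^{-j}t^l\tilde\eta^{\,i},\qquad l,i\ge0,\quad l+inhp\le jbp .
\]
Clearly $R_jR_{j'}\subseteq R_{j+j'}$.
By the relation $\tilde\mu(\tilde\eta)=0$, the elements with $i<e$ already span $R_j$.
Their reductions are linearly independent over $k$, so
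\begin{equation}
R_j\cap p^v\mathcal E=p^vR_j\qquad\text{for all } v\ge0 .
\label{strict}
\end{equation}

Note that $\partial\tilde\eta=-\tilde\mu_t(\tilde\eta)/\tilde\mu_Z(\tilde\eta)$, and that $\disc\tilde\mu/\tilde\mu_Z(\tilde\eta)$ is a universal polynomial with integer coefficients in $\tilde\eta$ and the coefficients of~$\tilde\mu$.
Together with \eqref{cramer}, this allows us to choose $b$, depending only on $n$ and $h$, so that
\begin{itemize}
\item[(a)] $R_1$ contains $1,t,\dots,t^p$, the entries of $t^{-1}A$, and the elements $\partial\delta/\delta$ and $\partial\tilde\eta$;
\item[(b)] $\bar R_1$ contains $1/\rho$, the coefficients of $\chi_1$ and $\chi_2$, and all $u/\bar g^p$ with $u\in k[t]$ and $\deg u\le2hp$; in particular it contains $\bar g^p$ and the entries of~$\Psi$.
\end{itemize}
From (a) we get $R_j\subseteq R_{j+1}$ and $\nabla M_n(R_j)\subseteq M_n(R_{j+1})$.
Modulo $p$ more is true.
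We have $\partial\bar R_j\subseteq\bar R_j$, because $\partial\bar\delta=\partial\eta=0$.
Moreover $\nabla^{p-1}=\sum_{l<p}C_l\partial^l$, where the $n^2\times n^2$ matrices $C_l$ have entries $u/\bar g^{p-1}$ with $\deg u\le h(p-1)$.
Thus (b) gives
\begin{equation}
\nabla^{p-1}M_n(\bar R_j)\subseteq M_n(\bar R_{j+1}).
\label{cheap}
\end{equation}

We also need a zero estimate:
\begin{equation}
\operatorname{ord}_{t=0}z\le ejbp\qquad\text{for } 0\ne z\in\bar R_j .
\label{zero}
\end{equation}
To see it, note that $z'=\bar\delta^jz$ is integral with $\|z'\|\le jbp$, so $\Nm(z')$ is a non-zero polynomial of degree at most $ejbp$.
The quotient $\Nm(z')/z'\in k((t))$ is integral over $k[t]$, hence lies in $k[[t]]$.
Therefore $\Nm(z')$ vanishes at $t=0$ at least to the same order as~$z$.

\smallskip
\emph{Step 3: the linearised equations.}
We claim that there is an integer $c\ge1$, depending only on $n$, such that $P\in M_n(\bar R_c)$ and, for all $X\in M_n(k((t)))$,
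\begin{equation}
PX+XP-X,\ \nabla X\in M_n(\bar R_j)\quad\Longrightarrow\quad X\in M_n(\bar R_{j+c}).
\label{solve}
\end{equation}
Write $\rho=\alpha\chi_1+\beta\chi_2$, where the coefficients of $\alpha$ and $\beta$ are universal polynomials in those of $\chi_1$ and $\chi_2$.
Then $P=\rho^{-1}\beta(\Psi)\chi_2(\Psi)$, and the first assertion follows from~(b).

For the second, put $P'=1-P$, $U=PX+XP-X$ and $X'=PXP'+P'XP$, so that $X'\in\mathcal X$.
We have
\begin{align*}
X-X'&=PUP-P'UP',\\
[\Psi,X']&=\bar g^p\,\nabla^{p-1}\big(P(\nabla X)P'+P'(\nabla X)P\big),
\end{align*}
the second equality by \eqref{pcurv}.
By the Cayley--Hamilton theorem,
\[
X'=-\omega(0)^{-1}\,\omega_1(\ad\Psi)\,[\Psi,X'],\qquad \omega_1(Z)=\frac{\omega(Z)-\omega(0)}{Z}.
\]
The coefficients of $\omega$ are universal polynomials in those of $\chi_1$ and $\chi_2$.
By (b) and \eqref{cheap}, each of the three formulas raises the index $j$ by an amount bounded in terms of~$n$.
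This proves the claim.

\smallskip
\emph{Step 4: lifting.}
We show that
\begin{equation}
\Pi=\sum_{j\ge0}p^j\Pi_j,\qquad \Pi_0\in M_n(R_c),\quad \Pi_j\in M_n(R_{4cj-c})\ \text{ for } j\ge1 .
\label{lift}
\end{equation}
Let $\Pi_0\in M_n(R_c)$ be any lift of~$P$.
Suppose that $j\ge1$ and that $\Pi=\Sigma+p^jX$, with $\Sigma=\sum_{i<j}p^i\Pi_i$ already constructed and $X\in M_n(\mathcal E)$.
The equations $\Pi^2=\Pi$ and $\nabla\Pi=0$ give
\begin{align*}
p^j(\Sigma X+X\Sigma-X)&\equiv\Sigma-\sum_{\substack{i,l<j\\ i+l\le j}}p^{i+l}\,\Pi_i\Pi_l\pmod{p^{j+1}},\\
p^j\,\nabla X&=-\nabla\Sigma .
\end{align*}
Both right-hand sides lie in $M_n(R_{4cj-2c})$.
Indeed, $\Sigma$ has index at most $4cj-3c$.
The product $\Pi_i\Pi_l$ has index $4c(i+l)-2c$ if $i,l\ge1$, at most $4c(j-1)$ if exactly one of $i,l$ is zero, and $2c$ if both are.
By \eqref{strict}, division by $p^j$ keeps the right-hand sides in $M_n(R_{4cj-2c})$.
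Now \eqref{solve} gives $\bar X\in M_n(\bar R_{4cj-c})$, and we take for $\Pi_j$ a lift of $\bar X$ to $M_n(R_{4cj-c})$.

\smallskip
\emph{Step 5: conclusion.}
By \eqref{lift} and (a), we can write $F=\sum_{j\ge0}p^jF_j$ with $F_j\in R_{j_0+4cj}$, where $j_0=cD+\lceil N/p\rceil$.
If $F\ne0$, let $v$ be the least valuation of its coefficients, and write $F=p^vG$.
Then $\bar G\ne0$ vanishes at $t=0$ to order at least $m$.
Since $p^vG\equiv\sum_{j\le v}p^jF_j\bmod p^{v+1}$, it follows from \eqref{strict} that $\bar G\in\bar R_{j_0+4cv}$.
The zero estimate \eqref{zero} yields $m\le ebp\,(j_0+4cv)$.
Consequently $v\ge\varepsilon m/p-N/p-D-1$ with $\varepsilon=1/(4bc\,n!)$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{th-main} gives $\sum_\sigma s_\sigma\ge\varepsilon[K:\Q]$ for every block that is not algebraic, with $\varepsilon$ depending only on $n$ and~$h$.
The theorem does not extend from blocks to arbitrary subspaces stable under the system: at a regular singular point all of these converge.
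\end{remark}

\begin{remark}
The closest earlier work known to us is that of B\'ezivin and Robba \cite{BR89a,BR89b}.
They combine $p$-adic continuation at infinitely many primes with the divergence of $\sum_p(\log p)/p$ to prove that certain solutions of inhomogeneous linear equations are rational.
Our argument follows that strategy, but the equation for $Y$ is non-linear, and the continuation takes place on a curve that changes with~$p$.
Splitting a connection by its $p$-curvature is standard \cite{Pu95}, and lifting such splittings goes back to Dwork and Robba \cite{DR77}.
The use of the auxiliary polynomial follows the algebraicity criteria of Andr\'e \cite{An89} and Bost \cite{Bo01}.
If the complementary block also converges under all embeddings, then the entries of $\Pi$ are $G$-functions, and one may appeal to the theorem of the Chudnovskys \cite{CC85} instead.
That theorem does not apply when only $V$ converges, as in Theorem~\ref{th-two}.
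\end{remark}

\section{Stokes matrices over the rationals}
\label{s3}

Let $K_0\subset\C$ be $\Q$ or an imaginary quadratic field, and consider a system with coefficients in $K_0(x)$.
As before, $t$ is a suitable root of $x$ and $K$ is a finite extension of $K_0$, now taken inside~$\C$.
Convergence refers to this embedding.
We recall from \cite[Chapter~8]{PS03} the theorem of Ramis: the Galois group over the field of convergent Laurent series is generated, as an algebraic group, by the exponential torus, the formal monodromy and the Stokes matrices.
Hence a block converges exactly when the corresponding space of formal solutions is stable under all Stokes matrices.
The Stokes matrices are all trivial exactly when every block converges, that is, when $H$ converges.

\begin{theorem}
\label{th-dec}
For a system over $K_0(x)$ the following hold.
\begin{itemize}
\item[(i)] If $S$ is stable under $\operatorname{Gal}(\overline\Q/K_0)$, then $V_S$ converges if and only if it is algebraic.
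\item[(ii)] The Stokes matrices at $x=0$ are all trivial if and only if all blocks are algebraic.
\end{itemize}
There is an algorithm that decides each of these properties.
\end{theorem}

\begin{proof}
Algebraic blocks converge.
For the converse, let $\sigma$ be an embedding of~$K$.
Complex conjugation preserves convergence, so we may assume that $\sigma$ fixes $K_0$.
Then $\sigma V_S=V_{\sigma S}$, by the uniqueness of the formal decomposition.
In both (i) and (ii), the blocks in question therefore converge under all embeddings, and Theorem~\ref{th-main} applies.

To test a block, we run two procedures in parallel.
The first computes the Stokes matrices with increasing precision and rigorous error bounds, by van der Hoeven's algorithm \cite{Ho07b}.
It stops once the block is seen not to be stable, which happens exactly when the block diverges.
The second uses the form $A=\Lambda+B$ of Section~\ref{s2}.
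Partition $A$ according to $n=r+(n-r)$.
The matrix $Y$ satisfies
\[
\theta Y=A_{21}+A_{22}Y-YA_{11}-YA_{12}Y,\qquad Y(0)=0,
\]
and it is the only power series solution, because the mixed differences $\lambda_i-\lambda_j$ have poles.
We enumerate all matrices of algebraic power series over $\overline\Q$ and test this equation exactly.
This procedure stops exactly when the block is algebraic.

In case (i), precisely one of the two procedures stops.
In case (ii), we run them for all blocks, until either one block is found to diverge or all are found to be algebraic.
\end{proof}

Local criteria based on Stokes matrices usually give only sufficient conditions for global properties, as is pointed out in \cite{LMR26}.
Over $K_0$ and under a genericity assumption, one irregular point already sees all but an abelian part of the global Galois Lie algebra.
Let $G_0\subseteq G$ be the differential Galois groups over $\C(\{x\})$ and over $\C(x)$, with Lie algebras $\mathfrak g_0\subseteq\mathfrak g$.

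\begin{theorem}
\label{th-gal}
Suppose that $q_1,\dots,q_n\in x^{-1}K_0[x^{-1}]$ and that the differences $q_i-q_j$, $i\ne j$, are pairwise distinct.
Then $[\mathfrak g_0,\mathfrak g_0]=[\mathfrak g,\mathfrak g]$.
In particular, $G_0$ contains $SL_n$ whenever $G$ does.
\end{theorem}

\begin{proof}
The $q_i$ are distinct, so $L$ is diagonal.
In the basis of formal solutions, the weight spaces of the exponential torus on $\mathfrak{gl}_n$ are the space $\mathfrak t$ of diagonal matrices and the lines $\C E_{ij}$, $i\ne j$.
Each of $\mathfrak g_0$ and $\mathfrak g$ is therefore spanned by diagonal matrices and some of the $E_{ij}$, and its derived algebra is generated by those~$E_{ij}$.
It remains to show that the same $E_{ij}$ occur in both.

The space $\mathfrak h=\mathfrak t+\mathfrak g_0$ is a Lie algebra.
It is stable under diagonal matrices and under the identity component of $G_0$, which contains the unipotent Stokes matrices.
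So it is stable under~$G_0$.
Being a sum of weight spaces, it corresponds to a convergent block of the system $\theta X=[A,X]$, whose exponential parts $q_i-q_j$ are defined over~$K_0$.
By Theorem~\ref{th-dec} this block is algebraic, so $\mathfrak h$ is stable under the identity component of~$G$.
If now $E_{ij}\in\mathfrak g$, then $E_{ij}\in[\mathfrak g,\mathfrak t]\subseteq\mathfrak h$, and hence $E_{ij}\in\mathfrak g_0$.
\end{proof}

\begin{remark}
We do not know whether convergence under a single embedding suffices in Theorem~\ref{th-main} for an arbitrary number field.
If it does, then $\kappa$ and $\lambda$ in Theorem~\ref{th-eig} are never both algebraic; our method does not reach this.
For second order equations over $\Q(x)$, Theorem~\ref{th-dec} decides the convergence of each of the two formal solutions, with one exception.
When $q_1$ and $q_2$ are unramified and conjugate over a real quadratic field, it decides whether both solutions converge, but leaves open whether exactly one can.
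\end{remark}

\end{document}
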